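\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\BB{{\mathcal B}}
\def\DD{{\mathcal D}}
\def\PP{{\mathcal P}}
\def\e{\varepsilon}
\def\ti{\tilde}
\def\Sch{Schr\"odinger }
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\title{Mixed spectral problems with arbitrary uncertainty}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the recovery of a \Sch operator from a part of its potential and from intervals known to contain its eigenvalues. Makarov and Poltoratski found the `size of uncertainty' for two spectra, symmetric errors and the worst square summable potential. We compute it for every individual operator with summable potential, any collection of eigenvalues from any number of spectra, and arbitrary intervals. We also give a criterion for uniqueness which remains valid at the critical length. The main tool is a formula for the minimal exponential type of a function lying between two arbitrary obstacles. In particular, it describes all Beurling--Malliavin majorants. Examples and open problems conclude the paper.
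\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the recovery of the operator $Lu=-u''+qu$ on $[0,\pi]$ from spectral information which is both partial and inexact. The question leads to an old problem of Fourier analysis: how small can a non-zero function with bounded spectrum be?

For exact data the subject is classical. Borg \cite{Borg} showed that two spectra determine $q$. Hochstadt and Lieberman \cite{HL} traded one of the spectra for the potential on half of the interval, and del Rio, Gesztesy and Simon \cite{DGS,GS} found many other exchanges of this kind. Horv\'ath \cite{Horvath} considered eigenvalues taken from arbitrarily many spectra. He proved that, together with $q$ on $(0,a\pi)$, they determine the operator if and only if an associated exponential system is complete. The critical value of $a$ is then given by the Beurling--Malliavin (BM) theorem \cite{BM2}.

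Inexact data were brought into this picture by Makarov and Poltoratski \cite{MP}. Suppose that the square root of the $n$-th point in the union of the Dirichlet--Dirichlet and Neumann--Dirichlet spectra is known with an error $\e_n>0$. They call the \emph{size of uncertainty} the infimum of those $a$ for which this information and the potential on $(0,a\pi)$ always determine an operator with $q\in L^2$. By their main theorem it equals
\begin{equation}\label{eMP}
\sup\Big\{D_*(\Phi)\ :\ \Phi\subset\mathbb Z,\ \sum_{n\in\Phi,\ n>0}\frac{\log_-\e_n}{1+n^2}<\infty\Big\},
\end{equation}
where $D_*$ is the interior BM density. The theorem is presented again in the recent surveys \cite{MPZ,Lectures}, and we know of no stronger result.

Formula \eqref{eMP} refers to the worst operator in the class, to two particular spectra, and to symmetric errors. It does not say what happens when $a$ equals the critical value. Our aim is to remove these four restrictions. We fix any $q\in L^1$ and any collection of its eigenvalues $E_n$, each with its own boundary condition at $0$. All that is known about $E_n$ is that it belongs to an interval $J_n$. The interval may be a point or a half-line, and $E_n$ may sit anywhere in it.

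In Section \ref{sSize} we show that, for eigenvalues bounded from below, the size of uncertainty of this individual operator is
$$U=\max\Big(0,\ 1-\frac D2\Big).$$
Here $D$ is a new density of BM type, calculated from the points $\sqrt{E_n}$ and the distances from $E_n$ to the two ends of $J_n$. Without the lower bound the same formula holds unless the data determine the operator with no help from the potential. For the two spectra of \cite{MP} we get, for every $q\in L^1$,
\begin{equation}\label{eTwo}
U=\inf\Big\{a\ :\ \exists\text{ long }\{I_k\}\text{ in }\R_+,\ \ \#\{n\in I_k:\e_n>e^{-|I_k|}\}\le a|I_k|\ \ \forall k\Big\}.
\end{equation}
Long sequences of intervals are defined in Section \ref{sBM}. In words, on a stretch of length $l$ an eigenvalue counts as known precisely when its error is at most $e^{-l}$.

The critical length is treated in Section \ref{sCrit}. For every $a$ and all data, uniqueness holds if and only if an explicit system of linear inequalities has no non-zero solution. For exact data this is Horv\'ath's theorem in dual form. The criterion is not a density condition, and we show by an example that both answers occur at $a=U$.

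The results on the Gap and Type Problems used in \cite{MP} are replaced here with a different statement, which may be of independent interest. Given two arbitrary functions $\omega_\pm\ge0$ on $\R$, we find the infimum of the exponential types of non-zero bounded functions $F$ with $-\omega_-\le F\le\omega_+$. It equals $\pi D(\omega)$. The two theorems of Beurling and Malliavin \cite{BM1,BM2} are special cases, and both are used in the proof.

With $\omega_+=\omega_-$ we obtain a description of all BM majorants, with no assumption of regularity. Earlier criteria involve the least superharmonic majorant (Koosis \cite{K83}) or an equation for the Hilbert transform of an unknown function (Havin and Mashreghi \cite{HM}). For sufficient conditions and counterexamples see \cite{BH,Koosis,MNH,V}. Our density involves products of mutual distances, and in this it resembles the energy condition in Poltoratski's solutions of the Gap and Type Problems \cite{Gap,Type}. Sign conditions and interlacing sequences were studied, for measures with a spectral gap, by Mitkovski and Poltoratski \cite{Det}.

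The contents of the paper are as follows.

\begin{itemize}
\item In Section \ref{sData} we define the spectral data and the size of uncertainty.
\item In Sections \ref{sW} and \ref{sShift} we describe the Wronskians of pairs of operators and compare them with the shifts of the eigenvalues.
\item In Section \ref{sBM} we recall the BM theorems.
\item In Sections \ref{sChains}--\ref{sUpper} we introduce the density $D(\omega)$ and solve the problem with two obstacles.
\item In Sections \ref{sCrit} and \ref{sSize} we prove the two main theorems on \Sch operators.
\item In Sections \ref{sFinite} and \ref{sRobin} we consider finitely many spectra and other boundary conditions at $\pi$.
\item In Section \ref{sEx} we give examples and point out what remains open.
\end{itemize}

\section{Entire functions in spectral problems}

\subsection{The operator and its data}\label{sData}

Let $q\in L^1(0,\pi)$ be real. We consider $Lu=-u''+qu$ with the boundary conditions
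$$u(0)\cos\alpha+u'(0)\sin\alpha=0,\qquad u(\pi)=0,$$
where $0<\alpha\le\pi$, and denote the eigenvalues by $\lambda_1(q,\alpha)<\lambda_2(q,\alpha)<\dots$. The two spectra of \cite{MP} correspond to $\alpha=\pi$ and $\alpha=\pi/2$.

By \emph{spectral data} we mean a family $\DD=\{(\alpha_n,k_n,J_n)\}$, where $n$ runs over an arbitrary set, the pairs $(\alpha_n,k_n)$ are distinct, and each $J_n$ is a non-empty convex subset of $\R$. A potential $q$ \emph{fits} $\DD$ if
$$E_n:=\lambda_{k_n}(q,\alpha_n)\in J_n\quad\text{for all }n.$$

We fix such a $q$ and an exponent $1\le p\le\infty$. For $0\le a<1$ we say that $L$ is \emph{$a$-determined} if no real $\ti q\ne q$ with $\ti q-q\in L^p$ fits $\DD$ and coincides with $q$ on $(0,a\pi)$. The \emph{size of uncertainty} $U=U(q,\DD)$ is the infimum of such $a$. If there are none, $U=1$.

It is convenient to measure distance from the endpoint $\pi$. Put $Q(t)=q(\pi-t)$ and let $y(t,E)$ solve
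$$-y''+Qy=Ey,\qquad y(0)=0,\quad y'(0)=1.$$
We write $E=z^2$, $\eta=|\im z|$ and $\varphi(t,E)=z^{-1}\sin zt$. For $|z|\ge1$, uniformly for $Q$ in bounded subsets of $L^1$,
\begin{equation}\label{eAs}
y=\varphi+O(|z|^{-2}e^{\eta t}),\qquad y'=\varphi'+O(|z|^{-1}e^{\eta t}).
\end{equation}
Let $\theta(E)$ be the Pr\"ufer angle at $t=\pi$, so that $(y,y')(\pi,E)=r(E)(\sin\theta(E),\cos\theta(E))$ with $r>0$. It is a real-analytic bijection of $\R$ onto $(0,\infty)$ with positive derivative, and
$$\theta(\lambda_k(q,\alpha))=\alpha+(k-1)\pi.$$
Thus every real number is an eigenvalue for exactly one pair $(\alpha,k)$, and the $E_n$ are distinct.

\subsection{Wronskians}\label{sW}

Let $0<\ell\le\pi$. Functions from $L^p(0,\ell)$ are taken real and are extended by zero. For $h\in L^p(0,\ell)$ we mark with a tilde the objects related to $\ti Q=Q+h$ and put
$$W_h(E)=(y\ti y'-y'\ti y)(\pi,E)=\int_0^\ell h\,y\ti y\,dt.$$
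For $g\in L^p(0,\ell)$ we put
$$F_g(E)=\int_0^\ell g(t)\varphi^2(t,E)\,dt,\qquad \nu(E)=\int_0^\pi\varphi^2(t,E)\,dt.$$
Since $2z^2F_g(z^2)=\int g-\int g(t)\cos 2zt\,dt$, the function $F_g(z^2)$ has exponential type at most $2\ell$, is $O(z^{-2})$ on $\R$, and vanishes identically only if $g=0$. In the opposite direction we have the following.

\begin{lemma}\label{lPW}
Let $F$ be a real entire function such that $F(z^2)$ has exponential type at most $2\ell$ and $z^2F(z^2)\in L^1(\R)$. Then $F=F_g$ for some $g$ continuous on $[0,\ell]$.
\end{lemma}

\begin{proof}
By the Paley--Wiener theorem $z^2F(z^2)=\int_0^\ell k(t)\cos2zt\,dt$ with a real continuous $k$. Setting $z=0$ gives $\int k=0$. Take $g=-2k$.
\end{proof}

The next lemma says that near zero the Wronskians fill the linear space $\{F_g\}$. This use of transformation operators is due to Horv\'ath \cite{Horvath}; we include a proof of the version we need.

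\begin{lemma}\label{lW}
For every non-zero $h\in L^p(0,\ell)$ there is a non-zero $g\in L^p(0,\ell)$ with $W_h=F_g$. Conversely, for every $g\in L^p(0,\ell)$ of sufficiently small norm there is $h\in L^p(0,\ell)$ with $W_h=F_g$ and $\|h\|_p\le C\|g\|_p$.
\end{lemma}

\begin{proof}
Recall \cite[Section 1.2]{M} that $y(t)=\varphi(t)+\int_0^tK(t,s)\varphi(s)\,ds$, where $k(u,v)=K(u+v,u-v)$ solves
$$k(u,v)=\frac12\int_v^uQ+\int_0^v\!\int_v^uQ(u'+v')k(u',v')\,du'\,dv'.$$
By Gronwall's inequality in $v$, the map $Q\mapsto K$ is bounded and Lipschitz from bounded subsets of $L^1$ to the uniform norm. Extend $K(t,\cdot)$ to an odd function vanishing outside $[-t,t]$. The identity $\varphi(s)\varphi(s')=\varphi^2(\frac{s+s'}2)-\varphi^2(\frac{s-s'}2)$ gives
$$y(t)\ti y(t)=\varphi^2(t)+\int_0^tM_h(t,s)\varphi^2(s)\,ds,$$
$$M_h(t,s)=2K(t,2s-t)+2\ti K(t,2s-t)+2\int K(t,u)\ti K(t,2s-u)\,du.$$
Hence $W_h=F_g$ with
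$$g=h+V_hh,\qquad (V_hf)(s)=\int_s^\ell M_h(t,s)f(t)\,dt.$$
The kernel of the Volterra operator $V_h$ is bounded, so $1+V_h$ is invertible in $L^p(0,\ell)$. This proves the first statement. Furthermore, $\|V_h-V_{h'}\|\le C\|h-h'\|_p$ for $h,h'$ in the unit ball. Therefore, for small $g$, the map
$$h\mapsto(1+V_0)^{-1}\big(g-(V_h-V_0)h\big)$$
is a contraction of the ball of radius $2\|(1+V_0)^{-1}\|\,\|g\|_p$. Its fixed point is the required $h$.
\end{proof}

\subsection{The shift of the eigenvalues}\label{sShift}

The real-analytic function $T=\ti\theta^{-1}\circ\theta$ sends $\lambda_k(q,\alpha)$ to $\lambda_k(\ti q,\alpha)$ for all $k$ and $\alpha$.

\begin{lemma}\label{lShift}
For real $E$,
$$W_h(E)=c(E)\,\nu(E)\,(T(E)-E),$$
where $c$ is real-analytic and $c(E)\to1$ as $E\to\pm\infty$. There is $c_0>0$, depending only on $q$, such that $c\ge c_0$ on $\R$ whenever $\|h\|_1$ is small enough.
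\end{lemma}

\begin{proof}
By the definition of $T$ we have $(y,y')(\pi,E)=\kappa\,(\ti y,\ti y')(\pi,T(E))$, where $\kappa=r(E)/\ti r(T(E))$. Substituting this into $W_h$ and using Green's formula, we obtain the identity with
\begin{equation}\label{ec}
c(E)=\frac{\kappa}{\nu(E)}\int_0^\pi\ti y(t,E)\,\ti y(t,T(E))\,dt.
\end{equation}

To estimate $T$, follow the eigenvalue $E(s)$ of the potential $Q+sh$, $0\le s\le 1$, from $E(0)=E$ to $E(1)=T(E)$. If $y_s$ is its eigenfunction, then $E'(s)=\int hy_s^2/\int y_s^2$. By \eqref{eAs}, and trivially for bounded energies,
$$y_s^2(t)\le C(1+\eta)e^{-2\eta(\pi-t)}\int_0^\pi y_s^2,\qquad \eta=|\im\sqrt{E(s)}|.$$
So the function $\zeta(E)=\int_0^E(1+|u|)^{-1/2}du$ satisfies
$$\Big|\frac d{ds}\zeta(E(s))\Big|\le\frac{C(1+\eta)}{\sqrt{1+|E(s)|}}\int_0^\pi|h(t)|e^{-2\eta(\pi-t)}dt.$$
The right-hand side is $O(\|h\|_1)$. For fixed $h$ it tends to zero as $E(s)\to+\infty$, and also, by dominated convergence, as $E(s)\to-\infty$. Hence $w=\sqrt{T(E)}-\sqrt E$ is $O(\|h\|_1)$ for large $|E|$, and $w\to0$ as $E\to\pm\infty$.

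Suppose that $|w|\le1$ and $|E|$ is large. Comparing the vectors $(zy,y')(\pi,E)$ and $(z\ti y,\ti y')(\pi,T(E))$ by means of \eqref{eAs}, we find $\kappa=1+O(|w|+|z|^{-1})$. Since $\nu(E)\asymp|z|^{-2}\int_0^\pi e^{2\eta t}dt$, the integral in \eqref{ec} equals $\nu(E)(1+O(|w|+|z|^{-1}))$. Thus $c\to1$. Moreover, $c\ge1/2$ outside a fixed compact set when $\|h\|_1$ is small. On that set $c$ converges uniformly to $\nu^{-1}\int y^2>0$ as $\|h\|_1\to0$.
\end{proof}

\section{Majorants, densities and exponential type}

\subsection{The theorems of Beurling and Malliavin}\label{sBM}

We denote by $L^1_\Pi$ the space of functions summable with the weight $(1+x^2)^{-1}$, and by $\BB_\tau$ the space of real entire functions of exponential type at most $\tau$ which are bounded on $\R$. If $F\in\BB_\tau$ is non-zero and $|F|\le1$ on $\R$, then $|F(z)|\le e^{\tau|\im z|}$ and $\log|F|\in L^1_\Pi$.

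In this section intervals are bounded and have positive length, and $CI$ is the interval concentric with $I$ of length $C|I|$. A sequence of disjoint intervals $\{I_k\}$ is \emph{long} if
$$\sum\frac{|I_k|^2}{1+\dist^2(0,I_k)}=\infty,$$
and \emph{short} otherwise. Intervals of bounded length always form a short sequence, so they can be discarded from a long one. The exterior density $D^*(X)$ of a discrete real sequence $X$ is the supremum of those $d$ for which some long sequence satisfies $\#(X\cap I_k)\ge d|I_k|$ for all $k$.

\begin{theorem}[Beurling and Malliavin \cite{BM1,BM2}; see also \cite{Koosis}]\label{tBM}\

1) If $\Omega\ge0$ is a Lipschitz function from $L^1_\Pi$, then for every $\sigma>0$ there is a non-zero $B\in\BB_\sigma$ with $|B|\le e^{-\Omega}$ on $\R$.

2) If $\sigma>\pi D^*(X)$, then there is a non-zero $A\in\BB_\sigma$ vanishing on $X$.
\end{theorem}

The functions can be taken real, as we did, by passing to the real or imaginary part. In 2) repeated points are allowed and are counted with multiplicity. Indeed, one can replace the points $\xi\in X$ with distinct points $\xi^*$ such that $\sum|\xi-\xi^*|<\infty$ and then multiply by $\prod(z-\xi)/(z-\xi^*)$.

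We will recognize short sequences by a standard covering argument.

\begin{lemma}\label{lCover}
Let $\Omega\in L^1_\Pi$, $\Omega\ge0$ and $c>0$. If the intervals $I_k$ are disjoint and $\int_{3I_k}\Omega\ge c|I_k|^2$ for all $k$, then $\{I_k\}$ is short.
\end{lemma}

\begin{proof}
We may assume that $|I_k|\ge1$. Since $\int_{-R}^R\Omega=o(R^2)$, we have $|I_k|\le\dist(0,I_k)/8$ for all but finitely many $k$; discard the exceptions. From any finite subfamily Vitali's lemma selects intervals $I_k$ such that the $3I_k$ are disjoint and the $9I_k$ contain all members of the subfamily. The members lying in $9I_k$ contribute to the sum at most
$$\frac{C|I_k|^2}{1+\dist^2(0,I_k)}\le C'\int_{3I_k}\frac{\Omega(x)}{1+x^2}\,dx.$$
So the partial sums are bounded.
\end{proof}

\subsection{Chains and the density of a pair of obstacles}\label{sChains}

Let $\omega=(\omega_+,\omega_-)$ be a pair of arbitrary functions from $\R$ to $[0,\infty]$. We call $F$ \emph{subordinate} to $\omega$ if $-\omega_-(x)\le F(x)\le\omega_+(x)$ for all real $x$. This property survives multiplication by any function with values in $[0,1]$. Put
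$$\tau(\omega)=\inf\{\tau>0\ :\ \BB_\tau\text{ contains a non-zero function subordinate to }\omega\},$$
with $\inf\emptyset=\infty$.

Points $x_1<\dots<x_n$ of an interval $I$ form a \emph{chain in $I$} if there are alternating signs $s_j$, $s_{j+1}=-s_j$, such that
\begin{equation}\label{eChain}
\omega_{s_j}(x_j)\le e^{-|I|}\prod_{i\ne j}\frac{|x_j-x_i|}{|I|},\qquad j=1,\dots,n.
\end{equation}
All the factors are at most $1$. Hence the points of a chain which lie in a subinterval form a chain in that subinterval. Let $N(I)$ be the supremum of the numbers of points of chains in $I$. We define
$$D(\omega)=\sup\{d\ :\ \exists\text{ long }\{I_k\}\text{ such that }N(I_k)\ge d|I_k|\ \ \forall k\}$$
if $N(I)$ is finite for all $I$, and $D(\omega)=\infty$ otherwise.

\begin{theorem}\label{tMain}
For every pair $\omega$,
$$\tau(\omega)=\pi D(\omega).$$
\end{theorem}

If $\omega_\pm=0$ on $X$ and $\omega_\pm=\infty$ elsewhere, then $D(\omega)=D^*(X)$. If $\omega_\pm=e^{-\Omega}$ with a Lipschitz $\Omega\ge0$ from $L^1_\Pi$, then an interval with $N(I)\ge1$ contains a point where $\Omega\ge|I|$, and $D(\omega)=0$ by Lemma \ref{lCover}. So the theorem includes both parts of Theorem \ref{tBM}.

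When $\omega_+=\omega_-$ the signs in \eqref{eChain} play no role. Passing to real or imaginary parts, and multiplying by $z^{-1}\sin\e z$ to get into $L^2$, we obtain the following.

\begin{corollary}
A function $\omega:\R\to[0,\infty]$ is a BM majorant, i.e., for every $\sigma>0$ it majorizes at all points the modulus of a non-zero continuous $L^2$-function with spectrum in $[-\sigma,\sigma]$, if and only if $D(\omega,\omega)=0$.
\end{corollary}

\begin{remark}\label{rInv}
The number $\tau(\omega)$, and therefore $D(\omega)$, does not change if $\omega_\pm$ are replaced with $\min(\omega_\pm,1)$, or are multiplied by a function lying between $c(1+|x|)^{-m}$ and $C(1+|x|)^m$. It suffices to multiply $F$ by a small constant and an even power of $z^{-1}\sin\e z$.
\end{remark}

\subsection{The lower estimate}\label{sLower}

Let $F\in\BB_\tau$ be non-zero and subordinate to $\omega$, with $|F|\le1$ on $\R$. We prove that $D(\omega)\le\tau/\pi$. The reduction to real zeros and the use of ellipses below are borrowed from the proof of the second BM theorem, see \cite[Chapter IX]{Koosis}.

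\emph{Step 1: real zeros.} If $\lambda$ is a non-real zero of $F$, replace the factor $(1-z/\lambda)(1-z/\bar\lambda)$ with $(1-z\re\frac1\lambda)^2$. On $\R$ this multiplies $F$ by a function with values in $[0,1]$. The new function lies in $\BB_\tau$ and has the same first non-zero Taylor coefficient at $0$. Treating the non-real zeros one pair after another and using normal families, we may assume that all zeros of $F$ are real.

\emph{Step 2: chains force smallness.} Let $I^*$ be a closed interval containing $I$, and let $z_1,\dots,z_m$ be the zeros of $F$ in $I^*$, with multiplicities. Put
$$P(x)=\prod_{i=1}^m\frac{x-z_i}{|I|},\qquad H=F/P.$$
We claim that among any $m+2$ consecutive points $x_0<\dots<x_{m+1}$ of a chain in $I$ there is one at which
\begin{equation}\label{eSmall}
|H(x_j)|\le(m+1)\,e^{-|I|}\,\frac{x_{m+1}-x_0}{|I|}.
\end{equation}
The function $H$ has a constant sign on $I^*$. Changing the sign of $F$ and interchanging $\omega_\pm$ if necessary, we assume that $H>0$. Omit $x_0$ or $x_{m+1}$ so that the last of the remaining points has the sign $+$. For a remaining point $x_j$ let $\pi_j$ be the product of $|x_j-x_i|/|I|$ over the other $m$ remaining points. Comparing the leading coefficients in Lagrange's interpolation formula for $P$, we get
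$$\sum_j\frac{s_jP(x_j)}{\pi_j}=1.$$
So $s_jP(x_j)\ge\pi_j/(m+1)$ for some $j$. On the other hand, keeping in \eqref{eChain} only the factors from $\pi_j$ and the factor of the omitted point, we have
$$s_jP(x_j)H(x_j)\le\omega_{s_j}(x_j)\le e^{-|I|}\,\pi_j\,\frac{x_{m+1}-x_0}{|I|}.$$
This gives \eqref{eSmall}.

In particular $N(I)<\infty$ for every $I$. Otherwise there would be $m+2$ consecutive points of a chain arbitrarily close together, whereas $|H|$ is bounded below on $I^*$.

\emph{Step 3: the logarithmic integral.} Fix $d>\tau/\pi$. Choose $0<\delta<1/3$ and $\gamma>0$ so small that
$$(1+2\delta)^d\le e^{1/4},\qquad c_1:=d\gamma-\frac\tau\pi(1+4\delta)\sinh\gamma>0.$$
We show that there is $c>0$ such that every sufficiently large interval $I$ with $N(I)\ge d|I|$ satisfies
\begin{equation}\label{eLog}
\int_{3I}\log\frac1{|F|}\ge c|I|^2.
\end{equation}
Let $I^*$ be the closure of $(1+2\delta)I$, and let $m$, $P$, $H$ be as in Step 2.

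Suppose first that $m\le d|I|-2$. Then \eqref{eSmall} gives a point $x_j\in I$ with $|H(x_j)|\le d|I|e^{-|I|}$. By Hadamard's factorization $(\log|H|)''=-\sum(x-\lambda)^{-2}$, the sum being taken over the zeros of $H$, which are real. So $\log|H|$ is concave on $I^*$. Consequently $|H|\le|H(x_j)|$ on one of the two parts into which $x_j$ divides $I^*$. That part has length at least $\delta|I|$. On it $|P|\le(1+2\delta)^m\le e^{|I|/4}$, and hence $|F|\le e^{-|I|/2}$ if $|I|$ is large. This proves \eqref{eLog}.

Suppose now that $m>d|I|-2$. For $|s|\le\delta|I|$ let $[b-R,b+R]$ be the closure of $(1+4\delta)I+s$. It contains $I^*$ and lies in $3I$. Put
$$\mu(u)=\frac1{2\pi}\int_0^{2\pi}\log|F(b+R\cos(\vartheta+iu))|\,d\vartheta.$$
The same mean of $\log|z-z_i|$ equals $\log(R/2)+|u|$. The mean of $\log|H|$ is even and convex in $u$, hence non-decreasing for $u\ge0$. Together with $|F(z)|\le e^{\tau|\im z|}$ this gives
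$$\mu(0)+m\gamma\le\mu(\gamma)\le\frac{2R\tau}\pi\sinh\gamma.$$
Thus $-\mu(0)\ge c_1|I|-2\gamma$. Now $-\mu(0)$ is the integral of $\log(1/|F|)\ge0$ against the arcsine probability density of $[b-R,b+R]$. The integral of this density with respect to the shift $s$ is at most $1$ at every point. Integrating in $s$, we obtain
$$\int_{3I}\log\frac1{|F|}\ge2\delta|I|\,(c_1|I|-2\gamma),$$
and \eqref{eLog} follows again.

By \eqref{eLog} and Lemma \ref{lCover}, disjoint intervals with $N(I_k)\ge d|I_k|$ always form a short sequence. Hence $D(\omega)\le d$, as required.

\subsection{Construction of a subordinate function}\label{sUpper}

We first solve the problem on one interval. The argument is a form of Chebyshev alternation; the use of Helly's theorem in such questions is classical \cite{RS}.

\begin{lemma}\label{lLocal}
If $N(I)\le m$, then there are points $z_1,\dots,z_m$ in the closure $\bar I$ such that the polynomial $P(x)=\prod_{i=1}^m\frac{x-z_i}{|I|}$ satisfies
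$$-\omega_-\le e^{-|I|}P\le\omega_+\quad\text{on }I.$$
\end{lemma}

\begin{proof}
Let $\PP$ be the $m$-dimensional affine space of real polynomials of degree $m$ with leading coefficient $|I|^{-m}$. For $x\in I$ and $s=\pm$ consider the closed convex set
$$C_{x,s}=\{P\in\PP\ :\ sP(x)\le\min(e^{|I|}\omega_s(x),1)\}.$$
We check that any $m+1$ sets $C_{x_j,s_j}$ have a common point. If the $x_j$ are not distinct, take a polynomial vanishing at all of them. Otherwise let $x_0<\dots<x_m$. The polynomial $P_j=\prod_{i\ne j}(x-x_i)/|I|$ belongs to all of these sets except possibly the $j$-th, and $|P_j(x_j)|\le1$. If it misses the $j$-th set, then $s_j=(-1)^{m-j}$ and $e^{|I|}\omega_{s_j}(x_j)<|P_j(x_j)|$. If this happened for every $j$, the points would form a chain, contrary to $N(I)\le m$.

The sets $C_{x,\pm}$ taken at $m$ distinct points have compact intersection. By Helly's theorem, all the sets $C_{x,s}$ have a common point $P$. Move each zero of $P$ to the nearest point of $\bar I$. Conjugate zeros go to the same point, so on $I$ this multiplies $P$ by a function with values in $[0,1]$.
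\end{proof}

Let now $D(\omega)<d<\infty$ and $\sigma>\pi d/2$. We construct a non-zero subordinate function of type arbitrarily close to $2\sigma$. This will complete the proof of Theorem \ref{tMain}.

\emph{Step 1: a short partition.} Call an interval \emph{bad} if $N(I)>d|I|$ and \emph{good} otherwise. Every sequence of disjoint bad intervals is short. Put $u=2/d$. Only finitely many of the blocks $[2^ju,2^{j+1}u)$ and $[-2^{j+1}u,-2^ju)$, $j\ge0$, can be bad. Choose an interval $I_0=[-2^{j_0}u,2^{j_0}u)$, $j_0\ge0$, which contains them.

Bisect each of the remaining blocks repeatedly, splitting an interval whenever it is longer than $u$ and both of its halves are good. We obtain a partition of $\R\setminus I_0$ into good intervals $I_k$, $k\ge1$, each of which has length $u$ or has a bad half. The bad halves are disjoint, so $\{I_k\}$ is short. In particular $|I_k|=o(\dist(0,I_k))$. It follows that
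$$\rho(x)=\sup_{k\ge0}\ \big(|I_k|-\dist(x,I_k)\big)_+$$
is a Lipschitz function from $L^1_\Pi$.

For $k\ge1$ put $m_k=d|I_k|$, which is an even integer, and let $m_0\ge N(I_0)$ be any even integer. Let $P_k$ be the polynomial of degree $m_k$ given by Lemma \ref{lLocal} for $I_k$.

\emph{Step 2: half of the zeros.} List the zeros of each $P_k$ in non-decreasing order and split them into consecutive pairs $\xi\le\xi'$. The open intervals $(\xi,\xi')$, taken over all $k$, are disjoint. Let $X$ be the sequence of all the left members $\xi$. We claim that $D^*(X)\le d/2$.

Let $0<\delta<1$ and suppose that an interval $I$ disjoint from $\bar I_0$ contains at least $(1+2\delta)d|I|/2$ points of $X$. Each $P_k$ contributes $d|I_k|/2$ points, all in $\bar I_k$. So the intervals $\bar I_k$ meeting $I$ have total length at least $(1+2\delta)|I|$, and one of them has length at least $\delta|I|$. Then $\int_{3I}\rho\ge\delta^2|I|^2/2$. By Lemma \ref{lCover} such intervals $I$ cannot form a long sequence, and the claim follows.

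By Theorem \ref{tBM} there is a non-zero $A\in\BB_\sigma$ vanishing on $X$. Since there is room in the type, we can include a factor $z^{-1}\sin\e z$ and assume that $|A(z)|\le Ce^{\sigma|\im z|}/(1+|z|)$.

\emph{Step 3: the other half.} The function $A$ may have additional sign changes, which we remove by squaring. Consider Krein's product
$$\Theta(z)=\exp\sum\int_\xi^{\xi'}\Big(\frac1{t-z}-\frac t{1+t^2}\Big)dt=\prod\sqrt{\frac{1+\xi^2}{1+\xi'^2}}\ \frac{z-\xi'}{z-\xi}.$$
In the upper half-plane its argument lies in $[0,\pi]$, so $|\Theta(z)|\le C(1+|z|^2)/|\im z|$. Therefore $G=A^2\Theta$ is a real entire function with $|G(z)|\le Ce^{2\sigma|\im z|}/|\im z|$. Averaging the subharmonic function $\log|G|$ over unit discs removes the denominator. After multiplying $G$ by a positive constant we have $|G(z)|\le e^{2\sigma|\im z|}$.

The quotient $H_k=G/P_k$ is entire. Up to a positive constant, it is the square of a real entire function times the factors of $\Theta$ that come from the other polynomials. These factors are positive inside $I_k$. Hence $H_k\ge0$ on $I_k$. On the curve $\dist(z,I_k)=|I_k|$ we have $|P_k|\ge1$, and the maximum principle gives
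$$0\le H_k\le e^{2\sigma|I_k|}\quad\text{on }I_k.$$

\emph{Step 4: the multiplier.} By Theorem \ref{tBM}, for any $\e>0$ there is a non-zero $B\in\BB_\e$ with $|B|\le e^{-(\sigma+1)\rho}$. Put $F=GB^2\in\BB_{2\sigma+2\e}$. On $I_k$ we have
$$F=P_k\,H_kB^2,\qquad 0\le H_kB^2\le e^{-|I_k|}.$$
By the choice of $P_k$, the function $F$ is subordinate to $\omega$. \qed

\section{Applications to spectral problems with uncertainty}

\subsection{Uniqueness at every length}\label{sCrit}

We return to the setting of Section \ref{sData}. The first theorem says that the uniqueness problem for $L$ is equivalent to a linear one, in which $q$ enters only through the numbers $E_n$.

\begin{theorem}\label{tCrit}
Let $q\in L^1$ fit arbitrary spectral data $\DD$. Let $1\le p\le\infty$, $0\le a<1$ and $\ell=(1-a)\pi$. The following are equivalent.

1) $L$ is not $a$-determined.

2) There is a non-zero real $g\in L^p(0,\ell)$ such that
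\begin{equation}\label{eLin}
E_n+\frac{F_g(E_n)}{\nu(E_n)}\in J_n\quad\text{for all }n.
\end{equation}

If these conditions hold, then the second potential $\ti q$ can be found with $\|\ti q-q\|_p$ arbitrarily small.
\end{theorem}

The fraction in \eqref{eLin} is the first-order shift of the eigenvalue $E_n$ for the free operator. Since $J_n$ is convex and contains $E_n$, condition \eqref{eLin} survives multiplication of this fraction by any numbers from $[0,1]$. We use this repeatedly.

\begin{proof}
Suppose that 2) holds. By Lemma \ref{lW}, for small $s>0$ there is $h\in L^p(0,\ell)$ with $W_h=sF_g$ and $\|h\|_p=O(s)$. Clearly $h\ne0$. By Lemma \ref{lShift},
$$T(E_n)-E_n=\frac s{c(E_n)}\,\frac{F_g(E_n)}{\nu(E_n)},$$
and $0<s/c\le1$ for small $s$. So $T(E_n)\in J_n$, and $\ti q(x)=q(x)+h(\pi-x)$ fits $\DD$. It coincides with $q$ on $(0,a\pi)$.

Suppose that 1) holds, and let $h=\ti Q-Q\in L^p(0,\ell)$. As $h$ need not be small, the function $c$ from Lemma \ref{lShift} may change sign. However, it is analytic and tends to $1$ at $\pm\infty$, so it has finitely many real zeros. Let $S$ be the monic polynomial with the same real zeros, counted with multiplicity. Then $c/S$ is positive and bounded on $\R$, and $W_h/S$ is entire. We have $W_h/S=F_g$ for a non-zero $g\in L^p(0,\ell)$. This follows from Lemma \ref{lW} if $S=1$, and from Lemmas \ref{lW} and \ref{lPW} otherwise. Now
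$$\frac{F_g(E)}{\nu(E)}=\frac{c(E)}{S(E)}\,(T(E)-E)$$
and $T(E_n)\in J_n$. Hence a small positive multiple of $g$ satisfies \eqref{eLin}.
\end{proof}

\subsection{The formula for the size of uncertainty}\label{sSize}

Put
$$\e_n^+=\sup J_n-E_n,\qquad \e_n^-=E_n-\inf J_n.$$
Define obstacles by $\omega_\pm(\sqrt{E_n})=\e_n^\pm$ for $E_n\ge1$, and $\omega_\pm=\infty$ at all other points. Let $D=D(\omega)$. Adding a constant to $q$ and to all $J_n$ does not affect the problem, so part 1) below covers all data with eigenvalues bounded from below.

\begin{theorem}\label{tSize}
Let $q\in L^1$ fit $\DD$ and let $1\le p\le\infty$.

1) If $E_n\ge1$ for all $n$, then
$$U(q,\DD)=\max\Big(0,\ 1-\frac D2\Big).$$

2) For arbitrary $E_n$, either $L$ is $0$-determined or $U(q,\DD)=1-D/2$.
\end{theorem}

\begin{proof}
Suppose that $L$ is not $a$-determined, and take $g$ from Theorem \ref{tCrit}. Since $\nu\le\pi$ on $[1,\infty)$, the function $\pi^{-1}F_g(z^2)\in\BB_{2(1-a)\pi}$ is subordinate to $\omega$. By Theorem \ref{tMain}, $a\le1-D/2$. It remains to solve \eqref{eLin} when $\pi D<2\ell\le2\pi$.

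First we find a non-zero real entire function $F_1$ such that $F_1(z^2)$ is subordinate to $\omega$ and belongs to $\BB_\tau$ with $\tau<2\ell$. The even obstacles $\omega_\pm(|x|)$ have the same density $D$. Indeed, a chain splits into chains on the two half-lines, and a long sequence has a long part on one of them. Theorem \ref{tMain} gives a non-zero $f\in\BB_\tau$, $\tau<2\ell$, subordinate to the even obstacles. Let $F_1(z^2)$ be the even part of $f$ or, if $f$ is odd, the function $f(z)/z$.

1) Put $F(z^2)=sF_1(z^2)(z^{-1}\sin\e z)^4$ with small $\e,s>0$. By Lemma \ref{lPW}, $F=F_g$ with a continuous $g$ on $[0,\ell]$. Since $\nu(E)\ge c/E$ for $E\ge1$, we have
$$-\e_n^-/2\le F(E_n)/\nu(E_n)\le\e_n^+/2$$
when $s$ is small. This implies \eqref{eLin}.

2) Suppose that $L$ is not $0$-determined. Then $F_0=F_{g_0}$ satisfies \eqref{eLin} for some non-zero $g_0\in L^p(0,\pi)$. Let $\tau_0$ be the exponential type of $F_0(z^2)$. If $\tau_0\le2\ell$, then $g_0$ vanishes on $(\ell,\pi)$ by the Paley--Wiener theorem, and we are done. So let $\tau_0>2\ell$. We will imitate $F_0$ on $(-\infty,1]$ and $F_1$ on $[1,\infty)$.

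Write $F_0=\Phi R$, where $\Phi(E)=\pm E^m\prod(1-E/e_j)$ contains the zeros of $F_0$ in the half-plane $\re E\le1$ and is positive on $(1,\infty)$. The Blaschke condition for $F_0(z^2)$ gives $\sum|e_j|^{-1/2}<\infty$. Hence $\Phi(z^2)$ has zero type, and on $\R$
$$\log|\Phi(x^2)|\le\Omega(x):=m\log(1+x^2)+\sum\log\big(1+x^2/|e_j|\big).$$
The function $\Omega$ is Lipschitz and belongs to $L^1_\Pi$. The function $R(z^2)$ is of Cartwright class, has type $\tau_0$, and has no zeros in a sector around the imaginary axis. Its Poisson representation \cite[Chapter III]{Koosis} therefore gives
\begin{equation}\label{eR}
\log|R(-\eta^2)|\sim\tau_0\eta,\qquad\eta\to+\infty.
\end{equation}

The product over the zeros of $F_1$ in $(-\infty,1)$ likewise has zero type in $z$, and it can be normalized to be at least $1$ on $[1,\infty)$. Dividing by it, we may assume that $F_1$ has no zeros in $(-\infty,1)$. Choose $j\in\{0,1\}$ so that $(E-1)^jF_1R\ge0$ on $(-\infty,1]$. By Theorem \ref{tBM} there is a non-zero real entire $B$ such that $B(z^2)$ has arbitrarily small type and $|B(x^2)|\le e^{-\Omega(x)}(1+x^2)^{-2}$. (A multiplier $b$ is made even by passing to $b(z)b(-z)$.) Put
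$$F=s\,(E-1)^j\,\Phi B^2F_1.$$
Then $F(z^2)$ has type less than $2\ell$, and $F=F_g$ by Lemma \ref{lPW}. On $[1,\infty)$ the factor $F/F_1$ is non-negative and $O(sE^{-3})$. On $(-\infty,1]$ we have $F=F_0\cdot s(E-1)^jB^2F_1/R$. The last factor is non-negative, and it is $O(s)$ by \eqref{eR} since $\tau_0>2\ell$. So \eqref{eLin} holds for all $n$ when $s$ is small.
\end{proof}

The first alternative in 2) is decided by Theorem \ref{tCrit}, and it cannot be omitted. If the data are the exact eigenvalues $E_n=-n^2$, then $D=0$. Yet $L$ is $0$-determined, because the points $in$ violate the Blaschke condition.

\subsection{Finitely many spectra}\label{sFinite}

In this case the product in \eqref{eChain} can be dropped. Let $N_0(I)$ be the largest number of points $\sqrt{E_n}\in I$ which, listed in increasing order, satisfy alternately
$$\e_n^+\le e^{-|I|}\qquad\text{and}\qquad\e_n^-\le e^{-|I|},$$
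starting with either inequality.

\begin{corollary}\label{cFinite}
Suppose that $\alpha_n$ takes finitely many values and that $E_n\ge1$. Then $U=\max(0,1-D_0/2)$, where
$$D_0=\sup\{d\ :\ \exists\text{ long }\{I_k\}\text{ such that }N_0(I_k)\ge d|I_k|\ \ \forall k\}.$$
\end{corollary}

\begin{proof}
Since $N\le N_0<\infty$, we have $D\le D_0$. For the converse, call the points $\sqrt{E_n}$ nodes, and let $r$ be the number of spectra. Recall that $\sqrt{\lambda_k(q,\pi)}=k+O(1/k)$ and
$$\sqrt{\lambda_k(q,\alpha)}=k-\frac12+\frac{\frac12\int q-\cot\alpha}{\pi k}+o(1/k),\qquad \alpha<\pi.$$
So the nodes of one spectrum are $\delta$-separated for some $\delta>0$, and the distance from a node $x$ to any other node is at least $c/x$.

Let $\{I_k\}$ be long, with $N_0(I_k)\ge d|I_k|$. Intervals with $|I_k|^2\le\dist(0,I_k)$ form a short sequence and may be discarded. Fix an integer $M\ge2r/\delta+2$ and cut $I_k$ into $M$ equal parts. One of them, $I_k'$, contains at least $d|I_k'|$ of the points counted by $N_0(I_k)$. The sequence $\{I_k'\}$ is still long.

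Let $x\in I_k'$ be a node. Consider the nodes $x'\in I_k'$ of one spectrum on one side of $x$. The nearest of them is at distance at least $c/x$, and the following ones are at distances at least $\delta,2\delta,\dots$. Using $n!/t^n\ge e^{-t}$ and $x\le|I_k|^2+|I_k|$, we get
$$\prod_{x'\ne x}\frac{|x-x'|}{|I_k'|}\ge\Big(\frac c{x|I_k'|}\Big)^{2r}e^{-2r|I_k'|/\delta}\ge e^{-(M-1)|I_k'|}$$
when $|I_k|$ is large. As $e^{-|I_k|}=e^{-M|I_k'|}$, the chosen points form a chain in $I_k'$. Hence $D\ge d$.
\end{proof}

In particular, we obtain the two-spectra theorem with uncertainty for each individual operator.

\begin{corollary}\label{cTwo}
Let $q\in L^1$, and let $1\le E_1<E_2<\dots$ be the union of its spectra for $\alpha=\pi/2$ and $\alpha=\pi$. Let $J_n=\{E:|E-E_n|\le\e_n\}$, where $0\le\e_n\le\infty$. Then $U$ is given by \eqref{eTwo}. It depends neither on $q$ nor on $p$.
\end{corollary}

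\begin{proof}
We have $\sqrt{E_n}=n/2+o(1)$. So, up to two points per interval, passing from the nodes to their indices doubles the intervals. The threshold becomes $e^{-|I|/2}$. It can be replaced with $e^{-|I|}$ by choosing the better half of each interval, as in the last proof. Thus $D_0/2$ is the supremum of those $d$ for which $\#\{n\in I_k:\e_n\le e^{-|I_k|}\}\ge d|I_k|$ on a long sequence in $\R_+$. Now count the remaining integers of $I_k$.
\end{proof}

By Remark \ref{rInv}, it makes no difference whether the errors are measured for $E_n$ or for $\sqrt{E_n}$. Hence the value \eqref{eMP}, found in \cite{MP} for the worst operator with $q\in L^2$, coincides with \eqref{eTwo} and is the size of uncertainty of every operator with $q\in L^1$.

\subsection{Other boundary conditions at $\pi$}\label{sRobin}

Theorems \ref{tCrit} and \ref{tSize} remain true for the condition $u'(\pi)+\beta u(\pi)=0$, if $\beta\in\R$ is recovered together with $q$. In the statements, $\varphi=\cos zt$ and $g$ ranges over the measures from $L^p(0,\ell)\oplus\R\delta_0$. The proofs need only the following changes.

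Now $y(0)=1$, $y'(0)=\beta$ and $W_h=\int y\ti y\,dh$, where $h=(\ti Q-Q)\,dt+(\ti\beta-\beta)\delta_0$. The error terms in \eqref{eAs} are multiplied by $|z|$, and so is the size of $\varphi$. Lemma \ref{lPW} requires only $F(z^2)\in L^1(\R)$, because $\cos2zt=2\varphi^2(t)-\varphi^2(0)$. In Lemma \ref{lW} the kernel $K$ from \cite[Section 1.2]{M} is locally Lipschitz in $(Q,\beta)$, and
$$\varphi(s)\varphi(s')=\varphi^2\big(\tfrac{s+s'}2\big)+\varphi^2\big(\tfrac{s-s'}2\big)-\varphi^2(0).$$
The last term adds to $V_h$ a rank one operator from $L^p$ to $\R\delta_0$. Since $V_h\delta_0=0$, the operator $1+V_h$ is still invertible.

\section{Further examples and open problems}\label{sEx}

\subsection{Examples}

\begin{example}[The lengths of the intervals are not enough]
Take the two spectra of Corollary \ref{cTwo}, with closed intervals $J_n$ of length $1$. If every $E_n$ is the midpoint of $J_n$, or if every $E_n$ is the left end, then $N_0\le1$ and $U=1$. If $E_n$ is the left end for even $n$ and the right end for odd $n$, then $D_0=2$ and $U=0$.
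\end{example}

\begin{example}[Clusters]
Fix $b\ge1$ and $A>0$. Suppose that, for every integer $j\ge1$ and all boundary conditions, each eigenvalue with $\sqrt E\in[bj,bj+e^{-j}]$ is known with error $e^{-Aj}$. Let $m$ be the least integer with $m\ge A$. Then
$$U=\max\Big(0,\ 1-\frac m{2b}\Big),$$
which is a step function of the accuracy. Indeed, a small multiple of $\sin^m(\pi z/b)$ is subordinate to $\omega$, so $D\le m/b$. Conversely, take $m$ equally spaced points in each cluster inside $I=[x,(1+\delta)x]$. For a point of the $j$-th cluster the product in \eqref{eChain} is at least $e^{-(m-1)j-C|I|}$. Since $m-1<A$, these points form a chain when $\delta$ is small and $x$ is large. Hence $D\ge m/b$. Without the product in \eqref{eChain} we would get $D=\infty$.
\end{example}

\begin{example}[The critical length]
Let $\lambda_n\ge1$ be the Dirichlet--Dirichlet eigenvalues, known with errors $e^{-n}$. Then $U=1/2$. Put $\Delta(E)=y(\pi,E)$. A small multiple of $\Delta(E)/((E-\lambda_1)(E-\lambda_2))$ satisfies Lemma \ref{lPW} with $\ell=\pi/2$ and solves \eqref{eLin}. So $L$ is not $\frac12$-determined.

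Now add the Neumann--Dirichlet eigenvalues $\lambda_n'$ with $n=2,4,8,\dots$, also with errors $e^{-n}$. Still $U=1/2$, but $L$ becomes $\frac12$-determined. To see this, let $g\in L^1(0,\pi/2)$ satisfy \eqref{eLin}. By \eqref{eAs} and the residue theorem,
$$\frac{F_g(E)}{\Delta(E)}=\sum\frac{c_n}{E-\lambda_n},\qquad c_n=\frac{F_g(\lambda_n)}{\Delta'(\lambda_n)}=O(e^{-n}).$$
At the added points $\lambda_n'$ this sum is $O(e^{-n})$. Expanding it in powers of $1/E$ along these points, we find that $\sum c_n\lambda_n^j=0$ for all $j\ge0$. The function $\sum c_n\cos(t\sqrt{\lambda_n})$ is analytic in a strip around $\R$, and all its derivatives vanish at $0$. Hence all $c_n=0$ and $g=0$.
\end{example}

\subsection{Problem 1: A known Robin condition at $\pi$}

If the constant $\beta$ of Section \ref{sRobin} is known in advance, the formula for $U$ can fail. By Ambarzumian's theorem \cite{A}, a constant potential is determined by its Neumann--Neumann spectrum alone, although $D=1$. Knowledge of $\beta$ imposes one non-linear condition on $g$. We have not determined for which operators and data this condition lowers the size of uncertainty.

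\subsection{Problem 2: The potential on other sets}

Everything above depends on the potential being known near the endpoint at which the boundary condition varies. This is what turns the missing information into a bound on exponential type. Our results do not cover a potential known near the other endpoint, or near both, which are the subject of Problems 1 and 2 in \cite{MP}. It would be interesting to find an analog of Theorem \ref{tMain} for functions whose spectrum lies in two intervals.

\end{document}
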